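# Gaussian and stable limits of the random heat equation in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gu, Ryzhik and Zeitouni proved that the heat equation with a space-time correlated Gaussian potential has Edwards–Wilkinson fluctuations in $d\ge3$ when the coupling is small. We remove the smallness assumption. Let $p$ be the order above which the moments of the solution are intermittent. Weak disorder forces $p\ge1+2/d$, and we identify the limit of the fluctuations whenever $p>1+2/d$. It is the Edwards–Wilkinson field if $p>2$, and the same field after a $\sqrt{\log}$ correction if $p=2$. If $p<2$, it solves the heat equation with additive $p$-stable noise. All three cases occur in every dimension $d\ge3$.

## 1 Introduction

This paper concerns the large scale behavior of
$$\partial_tu=\tfrac12\Delta u+\lambda Vu,\qquad V(t,x)=\int\phi(t-s)\psi(x-y)\,dW(s,y),\qquad x\in\mathbb R^d,\ d\ge3. \tag{1.1}$$
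The setting is that of [GRZ]. The noise $dW$ is white in space-time, and $\phi,\psi$ are smooth, non-negative and non-zero. The function $\phi$ is supported in $[0,1]$, and $\psi$ is even and supported in $\{|x|\le1/2\}$. We also allow the *white case* $\phi=\delta_0$, with (1.1) read in the Itô sense. Put $u_\varepsilon(t,x)=u(t/\varepsilon^2,x/\varepsilon)$, with $u_\varepsilon(0,\cdot)=u_0\in C_b(\mathbb R^d)$.

Let $u^{\mathbf 1}$ be the solution with initial value $1$, and define
$$\gamma(q)=\lim_{T\to\infty}\frac1T\log\mathbb E\,u^{\mathbf 1}(T,0)^q,\qquad p=p(\lambda)=\sup\{q\ge1:\gamma(q)=q\gamma(1)\}.$$
For every $\lambda$, [GRZ] constructs an effective diffusivity $\boldsymbol a_{\rm eff}$ and constants with $\log\mathbb Eu^{\mathbf 1}(T,0)=c_1T+c_2+o(1)$. In the white case $\boldsymbol a_{\rm eff}=I$ and $c_1=c_2=0$. We write $\bar u$ and $\bar g$ for the solutions of $\partial_tf=\frac12\nabla\cdot\boldsymbol a_{\rm eff}\nabla f$ with initial values $u_0$ and $g$.

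For $1<\alpha\le2$, let $\dot{\mathcal L}_\alpha$ be the space-time noise with $\mathbb E\exp(i\int f\,d\mathcal L_\alpha)=\exp\iint\Psi_\alpha(f)\,ds\,dx$, where
$$\Psi_2(y)=-\frac{y^2}2,\qquad \Psi_\alpha(y)=\int_0^\infty(e^{iys}-1-iys)\,\alpha s^{-1-\alpha}ds\quad(\alpha<2).$$

**Theorem 1.1.** *Assume $p(\lambda)>1+2/d$ and let $\alpha=\min(p,2)$. There is a function $\ell>0$, slowly varying at $0$ and depending only on $d,\lambda,\phi,\psi$, with the following property. For all $t>0$ and $g\in C_c^\infty(\mathbb R^d)$, as $\varepsilon\to0$,*
$$\int u_\varepsilon(t,x)e^{-c_1t/\varepsilon^2-c_2}g(x)\,dx\to\int\bar u(t,x)g(x)\,dx \tag{1.2}$$
*in probability, and*
$$\frac1{\varepsilon^{d-(d+2)/\alpha}\,\ell(\varepsilon)}\int\big(u_\varepsilon-\mathbb Eu_\varepsilon\big)(t,x)\,e^{-c_1t/\varepsilon^2-c_2}g(x)\,dx\Rightarrow\int\mathscr U(t,x)g(x)\,dx, \tag{1.3}$$
*jointly for finitely many pairs $(t,g)$. The limit solves*
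$$\partial_t\mathscr U=\tfrac12\nabla\cdot\boldsymbol a_{\rm eff}\nabla\mathscr U+\bar u\,\dot{\mathcal L}_\alpha,\qquad\mathscr U(0,\cdot)=0 .$$
*Moreover:*

1. *if $p>2$, then $\ell$ is the constant $\nu\in(0,\infty)$ of (3.8);*
2. *if $p=2$, then $\ell(\varepsilon)\asymp\sqrt{\log(1/\varepsilon)}$;*
3. *if $p<2$, then $\ell(\varepsilon)\asymp1$.*

The second theorem shows that the hypothesis covers all of weak disorder except the borderline $p=1+2/d$, and that none of the three cases is empty.

**Theorem 1.2.** *Let $\mathcal M_T=e^{-c_1T}u^{\mathbf 1}(T,0)$.*

1. *$\mathcal M_T$ is bounded in $L^2$ if and only if $p>2$. This holds for small $\lambda$.*
2. *If $p>1+2/d$, then $\mathcal M_T$ is uniformly integrable. If $p<1+2/d$, then $\mathcal M_T\to0$ in probability.*
3. *The function $p(\lambda)$ takes every value in $[1+2/d,2]$, and $\{\lambda:1+2/d<p(\lambda)<2\}$ is open.*
4. *In the white case there are $0<\lambda_2<\lambda_c<\infty$ such that the three cases of Theorem 1.1 are $\lambda<\lambda_2$, $\lambda=\lambda_2$ and $\lambda_2<\lambda<\lambda_c$. For $\lambda>\lambda_c$, $\mathcal M_T\to0$ in probability.*

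### 1.1 Background and related problems

For small $\lambda$, Theorem 1.1 is the main theorem of [GRZ], with $\nu=\lambda\nu_{\rm eff}$. The corrector approach of [DGRZ] also assumes small coupling. In the white case, the transition from weak to strong disorder was found in [MSZ]. The Edwards–Wilkinson limit in that case was extended to the whole $L^2$ regime by Cosco, Nakajima and Nakashima [CNN]. Lygkonis and Zygouras [LZ] did the same for lattice polymers.

To our knowledge, case 1 of Theorem 1.1 is new for potentials correlated in time. In cases 2 and 3, we know of no earlier identification of the limit for any of these models.

The proof replaces the fluctuation by a sum of independent contributions from mesoscopic boxes. A stable limit then requires the tail of one contribution to be regularly varying, which two-sided power bounds do not give. We obtain it from Ehrhard's inequality [E], using that the logarithm of a partition function is convex in the noise. That inequality was applied to lower tails of convex functionals in [PV], and to comparisons of polymer moments in [LX].

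Three questions are not settled here. We do not treat $p=1+2/d$. We do not show that $\ell$ converges in case 3, or that $\ell/\sqrt{\log(1/\varepsilon)}$ converges in case 2. Outside the white case, we do not show that $p(\lambda)$ is monotone.

### 1.2 Connections to directed polymers

The closest results beyond the $L^2$ regime concern lattice polymers in an independent environment. Junk [J1] found the fluctuation exponent, up to $o(1)$, and the bound $p\ge1+2/d$. Junk and Lacoin [JL1] extended these results and proved that the partition function has a tail of order $v^{-p}$. They left open the exact order of the fluctuations and their limit. Junk and Nakajima [JN] conjectured a limit driven by Lévy noise, and a Gaussian limit with a logarithmic correction at the $L^2$ threshold. Theorem 1.1 answers the corresponding questions for (1.1). Its proof needs Gaussian disorder.

Several of our tools come from this literature. Growth over logarithmic times (Lemma 4.2) is used in [J1, JL2]. Proposition 5.2 is the analogue of the main theorem of [JL1], and follows its scheme of restarting at a hitting time. Lattice counterparts of Proposition 3.1 are in [J2, JL3], and [J2] also studies the continuity and strict monotonicity of $p$. Comparisons with pinning models were used in [BS, BT] to show that weak disorder extends past the $L^2$ threshold. Lemma 4.4 combines such a comparison with hypercontractivity.

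**Organization of the paper.** Section 2 sets up the path decomposition. Section 3 proves Theorem 1.1, assuming a moment bound (Proposition 3.1) and a tail estimate (Proposition 3.2). Section 4 proves the moment bound and Theorem 1.2, and Section 5 proves the tail estimate. The Appendix contains a smoothing lemma.

## 2 Preliminaries: cutting and gluing paths

For a path $B$, put $X_k=(B_{k+r}-B_k)_{0\le r\le1}$ and
$$\Phi_B(s,y)=\lambda\int_{\mathbb R}\phi(r-s)\psi(B_r-y)\,dr .$$
Let $\Phi^T_B$ be the same integral over $r\in[0,T]$.

We use the annealed Markov chain of [GRZ, §4.1], which exists for every $\lambda$; see also [M]. Its transition density with respect to Wiener measure is bounded above and below. In particular, it mixes exponentially fast, and the reversed chain has the same properties. Let $\widehat{\mathbf P}$ be the law of its stationary version $(X_k)_{k\in\mathbb Z}$. By its construction, for $n=\lfloor T\rfloor\ge3$ we have on $[0,n+1]$
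$$e^{\frac12\|\Phi_B^T\|_2^2-c_1T-c_2}\,\mathrm{Wiener}(dB)=\beta_0(X_0)\,\beta_T(X_{n-1},X_n)\,\widehat{\mathbf P}(dB), \tag{2.1}$$
where $\beta_0,\beta_T\asymp1$ and $\widehat{\mathbf E}\beta_0\beta_T\to1$.

Under $\widehat{\mathbf P}$ the path satisfies an invariance principle with covariance $\boldsymbol a_{\rm eff}$ [GRZ, Proposition 4.1]. For $T\ge1$ we also have
$$\widehat{\mathbf E}\,e^{\sup_{r\le T}|B_r-B_0|}\le C^T,\qquad\widehat{\mathbf E}|B_T-B_0|^j\le C_jT^{j/2}. \tag{2.2}$$
The first bound follows from the bounded densities, and the second from [GRZ, Lemma 5.3]. None of these facts uses small $\lambda$. In the white case, $\widehat{\mathbf P}$ is Wiener measure and $\beta_0=\beta_T=1$.

Let $\mathfrak m$ be the measure on paths with Lebesgue distributed $B_0$ and with increments of law $\widehat{\mathbf P}$. It is invariant under spatial translations and integer time shifts. We write $\mathfrak m(H;\Gamma)=\int_\Gamma H\,d\mathfrak m$, $\square_x=x+[-\frac12,\frac12)^d$ and $\chi(x)=e^{-|x|}$.

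The density bounds allow us to *cut* the chain. That is, we may replace a bounded number of increments by independent Brownian ones, and the remaining stretches by independent stationary chains. This changes the measure by a factor bounded above and below. For example, suppose $H\ge0$ depends on the path up to time $k+1$, and $H'\ge0$ on the path from time $k+2$. Put $h(x)=\mathfrak m(H;B_{k+1}\in\square_x)$ and $h'(x)=\mathfrak m(H';B_{k+2}\in\square_x)$. Then
$$\sum_{x\in\mathbb Z^d}h(x)h'(x)\lesssim\mathfrak m(HH')\lesssim\sum_{x,y\in\mathbb Z^d}h(x)\chi(y-x)h'(y). \tag{2.3}$$
The comparison constants in this section are locally uniform in $\lambda\ge0$ and in the moment order $q>1$.

### The noise

For a region $A\subset\mathbb R^{d+1}$ that is bounded in time, set
$$\mathcal E_A(B)=\exp\Big\{\int_A\Phi_B\,dW-\frac12\int_A\Phi_B^2\Big\},\qquad K_A(B,B')=\int_A\Phi_B\Phi_{B'}\ge0 .$$
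*Slab* $k$ is $[k,k+1)\times\mathbb R^d$, and the *cell* $z=(k,x)\in\mathbb Z^{d+1}$ is $[k,k+1)\times\square_x$. Let $\Gamma_z$ be the set of paths that come within distance $1$ of $\square_x$ during $[k,k+2]$. Then $\mathcal E_z=1$ off $\Gamma_z$, and $\mathfrak m(\Gamma_z)\le C$. For $A=[k,l)\times\mathbb R^d$ we write $\mathcal E_{k,l}$ and $K_{k,l}$. These depend only on the paths during $[k,l+1]$.

Call $\varphi$ *admissible* if it is convex and increasing on $[0,\infty)$, $\varphi(0)=0$, and for some $j\ge1$ we have $\varphi(sx)\le s^j\varphi(x)$ for all $s\ge1$. Constants will depend on $\varphi$ only through $j$. We use powers, and dilates of
$$\varphi_j(x)=|x|^j\ \ (|x|\le1),\qquad\varphi_j(x)=j|x|-j+1\ \ (|x|>1),\qquad j=2,3 .$$
Suppose $A$ lies in $n\ge1$ slabs, and $\mu$ is a finite positive measure on paths, independent of the noise in $A$. Then
$$\varphi(\mu(1))\le\mathbb E\big[\varphi(\mu(\mathcal E_A))\,\big|\,\mu\big]\le C^n\varphi(\mu(1)). \tag{2.4}$$
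The lower bound is Jensen's inequality. The upper bound holds because $\mu(\mathcal E_A)/\mu(1)$ has $j$-th moment at most $\sup_B\mathbb E\mathcal E_A(B)^j\le C^n$. Replacing $\mathcal E_A$ by $1$ is called *erasing* $A$. It is the conditional expectation $\mathbb E_A$ that integrates out the noise in $A$.

Define
$$Z_{k,l}(x,y)=\mathfrak m(\mathcal E_{k,l};B_k\in\square_x,B_{l+1}\in\square_y),\qquad Z_n=\sum_yZ_{0,n}(0,y),\qquad Z_n^*=\sum_xZ_{-n,0}(x,0).$$
Both $Z_n$ and $Z_n^*$ are martingales of mean one. Regard $\chi$ as the matrix $\chi(y-x)$, and let
$$\mathcal Z_{k,l}=\chi Z_{k+3,l-2}\,\chi\quad(l-k\ge5),\qquad\mathcal Z_{k,l}=\chi\quad(0\le l-k<5).$$

**Lemma 2.1.** *Let $k_0\le\dots\le k_j$ with $j\le3$, let $A\subset[k_0,k_j+1)\times\mathbb R^d$, and let $f\ge0$. For admissible $\varphi$,*
$$\mathbb E\varphi\Big(\sum_{x_0,\dots,x_j}f(x_0,\dots,x_j)\,\mathfrak m\Big(\mathcal E_A;\bigcap_i\Gamma_{(k_i,x_i)}\Big)\Big)\lesssim\mathbb E\varphi\Big(\sum_{x_0,\dots,x_j}f(x_0,\dots,x_j)\prod_{i=1}^j\mathcal Z_{k_{i-1},k_i}(x_{i-1},x_i)\Big).$$
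*The matrices on the right are independent. The $i$-th may be replaced by its mean if $A$ misses the slabs strictly between $k_{i-1}$ and $k_i$.*

*Proof.* By (2.4), we may enlarge $A$ to full slabs, except in the stretches that are to stay empty. We may then erase the slabs $k_i-2,\dots,k_i+2$ for each $i$. Cut the chain on the windows $[k_i-1,k_i+3]$, merging windows that meet.

Suppose a window contains the indices $i,\dots,i'$. A Brownian path entering it at $y$ realizes the corresponding events and leaves at $y'$ with density at most
$$C\chi(y-x_i)\chi(x_{i+1}-x_i)\cdots\chi(y'-x_{i'}).$$
Indeed, its oscillation has all exponential moments, and its last unit step is Gaussian. The stretches between windows give the matrices $Z_{k_{i-1}+3,k_i-2}$, or their means. ∎

For $q>1$ put
$$r=\min(q,2),\qquad\kappa=\min\Big(\frac{d(r-1)}2,\frac32\Big),\qquad b_n=(1+n)^{-\kappa},\qquad a_n=\sum_y\|Z_{0,n}(0,y)\|_q^r .$$
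Note that $\kappa>1$ exactly when $q>1+2/d$. For $z=(n,x)$ with $n\ge0$, let $w(z)=w_n(x)=\|\mathcal Z_{0,n}(0,x)\|_q$ and $\bar w_n(x)=\mathbb E\mathcal Z_{0,n}(0,x)$. Erasing and cutting give $a_{n-5}\lesssim a_n$. Young's inequality, Lemma A.1, (2.2) and (2.4) then give
$$\sum_xw_n(x)^r\lesssim a_n,\qquad\sum_x\bar w_n(x)^r\lesssim b_n,\qquad w_n(x)\le C^{n+1}e^{-|x|/2}. \tag{2.5}$$

**Lemma 2.2.** *For $n=\lfloor T\rfloor$ we have $\|\mathcal M_T\|_q\asymp\|Z_n\|_q\asymp\|Z_n^*\|_q$. The limit*
$$\Lambda(q)=\lim_n\frac1n\log\mathbb EZ_n^q=\gamma(q)-q\gamma(1)$$
*exists, and is finite and convex for $q\ge1$.*

*Proof.* Use the Feynman–Kac formula and (2.1). Erase a bounded number of slabs at each end, and cut the chain next to the fixed endpoint. The heat kernel lies between $c1_{\square_0}$ and $C\sum_x\chi(x)1_{\square_x}$, so translation invariance gives $\|\mathcal M_T\|_q\asymp\|Z_n^*\|_q$. The law of $V$ is invariant under time reversal, so the same holds for $Z_n$.

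Erasing two slabs, and using (2.3) and Minkowski's inequality, gives $\|Z_{n+m+2}\|_q\lesssim\|Z_n\|_q\|Z_m\|_q$. Hence the limit exists. It is convex by Hölder's inequality. ∎

Finally, Burkholder's square function inequality implies that martingale differences satisfy
$$\Big\|\sum_i\Delta_i\Big\|_q^r\lesssim\sum_i\|\Delta_i\|_q^r. \tag{2.6}$$
Let $D_z=1-\mathbb E_z$. Revealing the cells of a set $A$ one at a time gives
$$\|F-\mathbb E_AF\|_q^r\lesssim\sum_{z\in A}\|D_zF\|_q^r. \tag{2.7}$$
Infinite sets of cells are handled by exhaustion. The operator $D_z$ replaces $\mathcal E_z$ by $\mathcal E_z-1$, and $|\mathcal E_z-1|\le(\mathcal E_z+1)1_{\Gamma_z}$. So Lemma 2.1 applies to all such differences.

## 3 Proof of Theorem 1.1

### Outline

Let $T=t/\varepsilon^2$. By the Feynman–Kac formula and (2.1),
$$F:=e^{-c_1T-c_2}\int u(T,x)g(\varepsilon x)\,dx=\mathfrak m(\mathcal E^T\rho),\qquad\rho=u_0(\varepsilon B_0)\beta_0\,g(\varepsilon B_T)\beta_T .$$
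Here $\mathcal E^T$ is defined like $\mathcal E$, with $\Phi^T_B$ in place of $\Phi_B$. The left side of (1.3) is $(F-\mathbb EF)/U$, where $U=U_\varepsilon=\varepsilon^{-(d+2)/\alpha}\ell(\varepsilon)$.

Set $\theta=1/(8(d+2))$ and $L=\lfloor\varepsilon^{-\theta}\rfloor$. Tile space-time by cubes $Q$ of $|Q|=L^{d+1}$ cells, and put $N=\varepsilon^{-d-2}/|Q|$. With $\Gamma_Q=\bigcup_{z\in Q}\Gamma_z$, define
$$Y_Q=\mathfrak m(\mathcal E_Q;\Gamma_Q),\qquad\xi_Q=Y_Q-\mathfrak m(\Gamma_Q)=\mathfrak m(\mathcal E_Q-1).$$
The $\xi_Q$ are independent copies of a centered variable $\xi\ge-C|Q|$. We will approximate $F-\mathbb EF$ by a linear combination of them. The proofs of the next two propositions are postponed to Sections 4 and 5.

**Proposition 3.1.** *Assume $p>1+2/d$. There is $\delta_0\in(0,1)$ such that*
$$\sup_n\big(\|Z_n\|_q+\|Z_n^*\|_q\big)<\infty,\qquad\sum_z(1+|z|)^{\delta_0}w(z)^r<\infty. \tag{3.1}$$
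*If $p\le2$, this holds for all $q<p$ close enough to $p$. If $p>2$, it holds for all $q\ge2$ close enough to $2$.*

**Proposition 3.2.** *Assume $1+2/d<p\le2$ and fix $A>1$. Uniformly for $\varepsilon^{-1}\le v\le\varepsilon^{-A}$, as $\varepsilon\to0$:*

*(a) $\mathbb P(\xi>v)\gtrsim|Q|v^{-p}$.*

*(b) $\mathbb E\varphi_2(\xi/v)\lesssim|Q|v^{-p}$ if $p<2$, and $\mathbb E\varphi_2(\xi/v)\lesssim|Q|v^{-2}\log v$ if $p=2$.*

*(c) $\log\mathbb P(\xi>v)$ is a locally Lipschitz function of $\log v$, and its derivative tends to $-p$.*

Order the cells lexicographically, time first, and denote this order by $\prec$. Then $\xi_Q$ is the sum over $z\in Q$ of the martingale differences $\Delta_z=\mathfrak m(\mathcal E_{Q\cap\{\prec z\}}(\mathcal E_z-1))$. A column sum of $\mathcal Z_{k,l}$ is a constant times a convex combination of copies of some $Z_n^*$. So Lemma 2.1 and (2.6) give, for admissible $\varphi$ and $q$ as in (3.1),
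$$\mathbb E\varphi(|\Delta_z|)\lesssim\sup_n\mathbb E\varphi(Z_n^*),\qquad\|\xi\|_q^r\lesssim|Q|,\qquad\|Y_Q\|_q\lesssim|Q|. \tag{3.2}$$

Let $\mathcal Q$ be the set of boxes whose time range lies in $[\varepsilon^{-1},T-\varepsilon^{-1}]$. In the next two lemmas, $q\le2$ is as in Proposition 3.1.

**Lemma 3.3.** *For a suitable translate of the tiling,*
$$\Big\|F-\mathbb EF-\sum_{Q\in\mathcal Q}\mathfrak m\big((\mathcal E_Q-1)\rho\big)\Big\|_q^q\lesssim\varepsilon^{-d-2+\theta\delta_0}.$$

**Lemma 3.4.** *There are numbers $\vartheta_Q$ such that*
$$\Big\|\sum_{Q\in\mathcal Q}\Big(\mathfrak m\big((\mathcal E_Q-1)\rho\big)-\vartheta_Q\xi_Q\Big)\Big\|_q^q\lesssim\varepsilon^{-d-2+1/8}.$$
*Let $\vartheta_\varepsilon(s,x)=\vartheta_Q$ when $(s/\varepsilon^2,x/\varepsilon)\in Q\in\mathcal Q$, and $0$ otherwise. Then $|\vartheta_\varepsilon|\lesssim(1+|x|)^{-d-1}$, and $\vartheta_\varepsilon(s,x)\to\bar u(s,x)\bar g(t-s,x)$ for $0<s<t$.*

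**Lemma 3.5.** *There is $U$, of the size stated in Theorem 1.1, such that, uniformly for bounded $y$,*
$$N\big(\mathbb Ee^{iy\xi/U}-1\big)\to\Psi_\alpha(y),\qquad N\big|\mathbb Ee^{iy\xi/U}-1\big|\lesssim|y|. \tag{3.3}$$

### Proof of (1.2) and (1.3)

We have $U\gtrsim\varepsilon^{-(d+2)/\alpha}$, and $\delta_0$ does not depend on $q$. Taking $q$ close to $\alpha$ therefore makes both errors $o(U)$ in $L^q$. By independence and dominated convergence,
$$\log\mathbb E\exp\Big\{\frac iU\sum_{Q\in\mathcal Q}\vartheta_Q\xi_Q\Big\}=\iint N\log\mathbb Ee^{i\vartheta_\varepsilon(s,x)\xi/U}\,ds\,dx\to\int_0^t\!\!\int\Psi_\alpha\big(\bar u(s,x)\bar g(t-s,x)\big)\,dx\,ds .$$
Since $\int\mathscr U(t,x)g(x)\,dx=\int_0^t\int\bar u(s,x)\bar g(t-s,x)\,d\mathcal L_\alpha$, this proves (1.3). For joint convergence, apply the argument to a linear combination. The averaging in the proof of Lemma 3.3 gives one tiling that works for all its terms.

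To see that $\ell$ varies slowly, take $u_0=1$. The variable $F$ for $(s\varepsilon,t,g)$ is the same as for $(\varepsilon,t/s^2,g(s\,\cdot))$. Comparing the two non-degenerate limits gives $U_{s\varepsilon}/U_\varepsilon\to s^{-(d+2)/\alpha}$.

Finally, $\varepsilon^dU\to0$ because $\alpha>1+2/d$. The mean of the left side of (1.2) converges to the right side for every $\lambda$ [GRZ, Lemma 4.2]. This proves (1.2). ∎

### Proofs of the lemmas

*Proof of Lemma 3.3.* Let $n=\lfloor T\rfloor$, $\hat g(y)=\sup_{\square_y}|g(\varepsilon\,\cdot)|$, and $G(k,x)=\|\sum_y\mathcal Z_{k,n}(x,y)\hat g(y)\|_q$. Jensen's inequality for the weights $\mathcal Z_{k,n}(x,\cdot)$ and translation invariance give
$$\sum_xG(k,x)^q\le\mathbb E\Big(\sum_y\mathcal Z_{k,n}(0,y)\Big)^q\sum_y\hat g(y)^q\lesssim\varepsilon^{-d}. \tag{3.4}$$
Apply Lemma 2.1 with first time $-1$ and last time $n$. Its proof is valid for $\mathcal E^T$, because the slabs $-1,n-1,n$, where $\Phi^T_B$ and $\Phi_B$ differ, are erased. For $z\prec z'$ we get
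$$\|D_{z}F\|_q\lesssim G(z),\qquad\|D_zD_{z'}F\|_q\lesssim w(z'-z)G(z'). \tag{3.5}$$
Let $F'$ be $F$ with all cells outside the boxes of $\mathcal Q$ erased. Only $O(\varepsilon^{-1})$ slabs are affected. So (2.7), (3.4) and (3.5) give $\|F-F'\|_q^q\lesssim\varepsilon^{-d-1}$.

Enumerate the remaining cells, and write $F'-\mathbb EF=\sum_z\Delta'_z$ as a sum of martingale differences. Let $Q(z)$ be the box containing $z$, and let $\mathcal F_Q$ be generated by the noise in $Q$. Then
$$\mathfrak m((\mathcal E_Q-1)\rho)=\mathbb E[F\mid\mathcal F_Q]-\mathbb EF=\sum_{z\in Q}\mathbb E[\Delta'_z\mid\mathcal F_Q].$$
The remaining error is thus the sum of the martingale differences $\Delta'_z-\mathbb E[\Delta'_z\mid\mathcal F_{Q(z)}]$. By (2.6) and then (2.7), its $q$-th moment is at most
$$C\sum_{Q(z)\ne Q(z')}\|D_zD_{z'}F\|_q^q .$$
Among the $|Q|$ translates of the tiling, the fraction separating $z$ from $z'$ is at most $C(|z-z'|/L)^{\delta_0}$. By (3.1), (3.4) and (3.5), the average of the last sum over the translates is $O(L^{-\delta_0}\varepsilon^{-d-2})$. ∎

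*Proof of Lemma 3.4.* Let $Q$ have time range $[k,k+L)$ and spatial center $x_Q$. Put $k'=k+L+1$ and $D=\sup_{[k,k']}|B-x_Q|$. The weight $\mathcal E_Q$ depends only on the path during $[k,k']$. By the Markov property, we may therefore replace $\rho$ by $\rho_Q=h_k^-(B_k,X_k)\,h_{k'}^+(B_{k'},X_{k'-1})$, where
$$h_l^-(y,\omega)=\widehat{\mathbf E}\big[u_0(\varepsilon(y+B_0-B_l))\beta_0\mid X_l=\omega\big],\qquad h_l^+(y,\omega)=\widehat{\mathbf E}\big[g(\varepsilon(y+B_T-B_l))\beta_T\mid X_{l-1}=\omega\big].$$
Define
$$\vartheta_Q=\widehat{\mathbf E}h^-_{k-L}(x_Q,X_0)\cdot\widehat{\mathbf E}h^+_{k'+L}(x_Q,X_0).$$
The invariance principle, mixing and $\widehat{\mathbf E}\beta_0\beta_T\to1$ give the convergence of $\vartheta_\varepsilon$. By (2.2), $|h_l^+(y,\cdot)|\lesssim(1+\varepsilon|y|)^{-2d-2}$. This gives the bound on $\vartheta_\varepsilon$, and also
$$|\rho_Q|+|\vartheta_Q|\lesssim(1+\varepsilon D)^{2d+2}(1+\varepsilon|x_Q|)^{-2d-2}. \tag{3.6}$$

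Next, write $h_k^-(y,\omega)=\widehat{\mathbf E}[h^-_{k-L}(y+B_{k-L}-B_k,X_{k-L})\mid X_k=\omega]$. By Lemma A.1, replacing the spatial argument by $x_Q$ costs $O(\varepsilon^{1/2}(L+|y-x_Q|))$. Removing the conditioning then costs $O(e^{-cL})$. The same applies to $h^+$, so
$$|\rho_Q-\vartheta_Q|\lesssim\varepsilon^{1/2}(L+D). \tag{3.7}$$

Bound $|\rho_Q-\vartheta_Q|$ by the geometric mean of (3.6) and (3.7). On $\{D\le L^2\}$, use $\|Y_Q\|_q\lesssim|Q|$. The other paths are negligible, because $\|\mathcal E_Q(B)\|_q\le C^L$ and $\mathfrak m(\Gamma_Q\cap\{D>s\})\le C^Le^{-s/3}$. We obtain
$$\big\|\mathfrak m\big((\mathcal E_Q-1)(\rho_Q-\vartheta_Q)\big)\big\|_q\lesssim\varepsilon^{1/4}L^{d+2}(1+\varepsilon|x_Q|)^{-d-1}.$$
These variables are independent and centered, and $L^{d+2}\le\varepsilon^{-1/8}$. Now sum using (2.6). ∎

*Proof of Lemma 3.5.* In each case below we will have $N\mathbb E\varphi_2(\xi/U)\lesssim1$. Since $\xi$ is centered, this gives the second part of (3.3).

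*Case $p>2$.* Let $o$ be the cell at the origin. Define, by monotone limit,
$$\nu^2=\iint e^{K_{\{\prec o\}}}\big(e^{K_o}-1\big)\,d\mathfrak m\,d\mathfrak m>0. \tag{3.8}$$
Up to translation, $\mathbb E\Delta_z^2$ is this integral with $\{\prec z\}$ restricted to $Q$. It is at most $\nu^2$, and tends to $\nu^2$ as the distance from $z$ to $Q^c$ grows. Hence $\nu<\infty$ by (3.2), and $\mathbb E\xi^2\sim\nu^2|Q|$.

Take $U=\nu\varepsilon^{-(d+2)/2}$. For some $q>2$, (3.2) gives $N\mathbb E|\xi/U|^q\lesssim N^{1-q/2}\to0$. Taylor's formula gives (3.3).

*Case $p<2$.* By Proposition 3.2, the equation $N\mathbb P(\xi>U)=1$ has a solution $U\asymp\varepsilon^{-(d+2)/p}$. For fixed $s>0$, part (c) gives $N\mathbb P(\xi>sU)\to s^{-p}$, while $\mathbb P(\xi<-sU)=0$ for small $\varepsilon$. Part (b) gives
$$N\mathbb E\big[(\xi/U)^2;|\xi|\le sU\big]\lesssim s^{2-p},\qquad N\mathbb E\big[|\xi/U|;|\xi|>sU\big]\lesssim s^{1-p}.$$
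So very small and very large values of $\xi/U$ are negligible in $N\mathbb E[e^{iy\xi/U}-1-iy\xi/U]$, and (3.3) follows.

*Case $p=2$.* For $\varepsilon^{-2}\le v\le\varepsilon^{-d-2}$ we have $\mathbb E[\xi^2\wedge v^2]\asymp|Q|\log v$. The upper bound is (b), and the lower bound follows by integrating (a) over $[\sqrt v,v]$. Hence $N\mathbb E[\xi^2\wedge U^2]=U^2$ has a solution $U\asymp\varepsilon^{-(d+2)/2}\sqrt{\log(1/\varepsilon)}$. For fixed $D>1$, part (c) gives
$$1\ge\frac N{U^2}\int_{U/D}^U2v\,\mathbb P(\xi>v)\,dv=(2\log D+o(1))\,N\mathbb P(\xi>U).$$
Thus $N\mathbb P(\xi>U)\to0$. Using (c) up to level $U^2$ and (b) above it, we get $N\mathbb E[|\xi/U|;|\xi|>sU]\to0$ for every $s>0$. Consequently $N\mathbb E[(\xi/U)^2;|\xi|\le sU]\to1$, and Taylor's formula gives (3.3). ∎

## 4 Moments of the partition function

### 4.1 A finite-size criterion

The first lemma rests on an analogue of the Simon–Lieb inequality of statistical mechanics.

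**Lemma 4.1.** *Let $q>1+2/d$. Exactly one of the following holds:*
$$\text{(S)}\quad\sum_nn^\delta a_n<\infty\ \text{ for all }0\le\delta<\kappa-1;\qquad\qquad\text{(G)}\quad\sum_{n\le m}a_n\ge c\,m^{\kappa-1}\ \text{ for all }m\ge1 .$$
*Here $c>0$ is locally uniform in $(\lambda,q)$. Property (S) is open in $(\lambda,q)$, and implies (3.1) for every $\delta_0<\kappa-1$.*

*Proof.* We first show that, for $0\le m\le n$,
$$a_n\le C\sum_{j=0}^m\sum_{l=m}^na_j\,b_{l-j}\,a_{n-l}. \tag{4.1}$$
Expand $Z_{0,n}(0,y)$ into martingale differences, revealing the cells before time $m$ in increasing order of time. Expand each term again, revealing the cells after time $m$ in decreasing order of time.

In the term indexed by the cells $(j,x)$ and $(l,x')$, all slabs strictly between $j$ and $l$ are erased. By Lemma 2.1, its norm is at most
$$Cw_j(x)\,\bar w_{l-j}(x'-x)\,w_{n-l}(y-x').$$
The initial terms of the two expansions obey the same bound with $(j,x)=(0,0)$ or $(l,x')=(n,y)$. Apply (2.6) twice, sum over $y$ and use (2.5). This gives (4.1).

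Fix $m_0\ge1$ and take $m=n-m_0$. For $n\ge m_0$, (4.1) becomes the renewal inequality
$$a_n\le\sum_{s=m_0}^n\mathsf k(s)a_{n-s},\qquad\mathsf k(s)=C\sum_{i\le m_0}a_ib_{s-i}.$$
The total mass of $\mathsf k$ is at most $C\sum_{i\le m_0}a_i(1+m_0-i)^{1-\kappa}$. Its average over $1\le m_0\le m$ is at most $Cm^{1-\kappa}\sum_{i\le m}a_i$.

Thus, if (G) fails with a small enough $c$, some $m_0$ gives mass less than one. For $\delta<\kappa-1$ and large $D$, we then still have $\sum_s\mathsf k(s)(1+s/D)^\delta<1$. This weight is submultiplicative. Multiplying the renewal inequality by it and summing over a finite range of $n$ gives a bound independent of the range. This is (S).

By (2.1), $a_n$ is comparable, locally uniformly in the parameters, to the same quantity defined with weighted Wiener measure. The latter is continuous in $(\lambda,q)$ by dominated convergence; note that $c_1$ is convex in $\lambda$, hence continuous. Under (S), $m^{1-\kappa}\sum_{n\le m}a_n\to0$. So (G) fails for all nearby parameters.

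Finally, reveal the cells of $Z_n$ in increasing order of time, and those of $Z_n^*$ in decreasing order. Lemma 2.1 and (2.6) bound both $\|Z_n-1\|_q^r$ and $\|Z_n^*-1\|_q^r$ by $C\sum_ka_k$. For the second part of (3.1), use the first bound of (2.5) when $|x|\le C'(1+n)$, with $C'$ large, and the last bound otherwise. ∎

### 4.2 The case $p\le2$

Suppose $p<\infty$, so that $\Lambda(p)=0$. We will repeatedly use the following consequence:
$$\text{if }\ \mathbb EZ_{M+n}^p\ge\eta\,\mathbb EZ_M^p\ \text{ for some $n$ and all $M$, then }\ \eta\le1. \tag{4.2}$$
For instance, erase slabs $k$ and $k+1$, and use (2.3) and $(\sum y_i)^p\ge\sum y_i^p$. This gives $\mathbb EZ_{M+k+2}^p\gtrsim\sum_x\mathbb EZ_{0,k}(0,x)^p\,\mathbb EZ_M^p$. Hence
$$\sup_k\sum_x\mathbb EZ_{0,k}(0,x)^p<\infty. \tag{4.3}$$

Let $\widetilde Z_m$ be the part of $Z_m$ that comes from paths with $\sup_{[0,m+1]}|B|\le m^2$.

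**Lemma 4.2.** *Let $q>p$. For all large $v$ there is $m\le C_q\log v$ with $\mathbb P(\widetilde Z_m\ge v)\ge v^{-q}$.*

*Proof.* Choose $q_0\in(p,q)$ at which $\Lambda$ is differentiable. Then $\Lambda(q_0)>0$ and $s:=\Lambda'(q_0)>0$. Under the measure tilted by $Z_m^{q_0}$, Chebyshev's inequality shows that $m^{-1}\log Z_m\to s$ in probability. Therefore
$$\mathbb P\big(Z_m\ge e^{(s-\delta)m}\big)\ge\exp\big\{m\big(\Lambda(q_0)-q_0(s+\delta)-o(1)\big)\big\}.$$
Take $\delta<s/2$ with $3q_0\delta<\Lambda(q_0)$, and $m=\lceil\log v/(s-2\delta)\rceil$. Then $\mathbb P(Z_m\ge2v)\ge2v^{-q}$ for large $v$. It remains to note that $\mathbb E(Z_m-\widetilde Z_m)\le C^me^{-m^2}$, by (2.2). ∎

**Lemma 4.3.** *Let $1\le p<\infty$ and $A,\delta>0$. For all large $n$,*
$$\sum_{k\le n}\sum_x\mathbb E\big[Z_{0,k}(0,x)^p;\,Z_{0,k}(0,x)\le n^A\big]\le n^\delta .$$

*Proof.* The terms with $|x|>n^2$ contribute $o(1)$, by (2.2). So do the remaining values below $n^{-2d-2}$. Group the rest by dyadic size and by the class of $(k,x)$ modulo $\lceil\log^3n\rceil$. There are $n^{o(1)}$ groups. So it suffices to prove, for each such class $\mathcal G$ of points and each $s>0$, that
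$$s^p\sum_{(k,x)\in\mathcal G}\mathbb P\big(Z_{0,k}(0,x)\ge s\big)\le n^{\delta/2}. \tag{4.4}$$

Apply Lemma 4.2 with $v=n^{2d+2}$. For $z=(k,x)\in\mathcal G$, let $S_z$ be the event $\{\widetilde Z_m\ge v\}$ translated by $(k+2,x)$. Let $E_z=S_z\cap\{Z_{0,k}(0,x)\ge s\}$. The probability $\pi=\mathbb P(S_z)$ lies in $[v^{-q},v^{-1}]$, so $|\mathcal G|\pi\le1/2$. If $z\prec z'$, then $E_z$ and $S_{z'}$ depend on disjoint parts of the noise. Bonferroni's inequality gives
$$\mathbb P\Big(\bigcup_zE_z\Big)\ge\frac\pi2\sum_{(k,x)\in\mathcal G}\mathbb P\big(Z_{0,k}(0,x)\ge s\big). \tag{4.5}$$

Consider the event that $z=(k,x)$ is the first index for which $E_z$ occurs. It depends only on the noise at times in $[0,k)\cup[k+2,k+m+2)$. On it, some $y$ determined by the same noise satisfies $Z_{k+2,k+m+2}(x,y)\gtrsim vm^{-2d}$.

In $Z_{M+n+m+4}$, erase the slabs $k,k+1,k+m+2,k+m+3$ and everything after time $k+m+4+M$. By (2.3), on the event above the result is at least $c\,svm^{-2d}$ times an independent copy of $Z_M$. Jensen's inequality and summation over $z$ give
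$$\mathbb EZ^p_{M+n+m+4}\gtrsim(svm^{-2d})^p\,\mathbb P\Big(\bigcup_zE_z\Big)\,\mathbb EZ_M^p .$$
By (4.2) and (4.5), the left side of (4.4) is at most $Cm^{2dp}v^{q-p}$. Take $q$ close to $p$. ∎

*Proof of Proposition 3.1 for $p\le2$.* Let $1+2/d<q<p$ and $A=1/(p-q)$. By (4.3), values of $Z_{0,k}(0,x)$ above $n^A$ contribute $O(1)$ to $\sum_{k\le n}a_k$. For the other values, apply Hölder's inequality between Lemma 4.3 and $\sum_{k\le n}\sum_x\mathbb EZ_{0,k}(0,x)=n+1$. We get
$$\sum_{k\le n}a_k\le n^{(p-q)/(p-1)+o(1)}.$$
As $q\uparrow p$, the number $\kappa-1$ stays bounded away from zero. So (G) fails for $q$ close to $p$, and Lemma 4.1 gives (3.1) with a fixed $\delta_0$. ∎

### 4.3 The case $p>2$

Let $P_\varrho$, for $0<\varrho\le1$, be the Ornstein–Uhlenbeck operator. It maps $e^{G-\mathbb EG^2/2}$ to $e^{\varrho G-\varrho^2\mathbb EG^2/2}$ for every linear functional $G$ of the noise. Nelson's theorem [N] states that
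$$\|P_\varrho S\|_{1+(q-1)/\varrho^2}\le\|S\|_q. \tag{4.6}$$

**Lemma 4.4.** *If (G) holds at $q=2$, then $p\le2$.*

*Proof.* In this proof $a_k$ is taken at exponent $2$, so $\kappa=3/2$. We have $\sum a_k^2=\infty$, since otherwise $\sum_{k\le m}a_k=o(\sqrt m)$, contrary to (G).

Let $\mathbf E$ denote expectation over independent paths of law $\mathfrak m(\,\cdot\,;B_0\in\square_0)$. Write $K=K_{0,n}(B,B')$ and $K_k=K_{k,k+1}(B,B')$. Fix $q\in(2,3]$. The Cameron–Martin formula gives
$$\mathbb EZ_n^q=\mathbf E_B\,\mathbb E\big(\mathbf E_{B'}\,e^K\mathcal E_{0,n}(B')\big)^{q-1}.$$
Given $B$, let $e_k$ be the restriction of $\Phi_B$ to slab $k$, normalized in $L^2$. The variables $\omega_k=\int e_k\,dW$ are independent standard Gaussians, whatever $B$ is. Moreover $\zeta_k:=\langle e_k,\Phi_{B'}\rangle\ge cK_k$.

Apply Jensen's inequality first conditionally on $(B,\omega)$, and then in $B$ for fixed $\omega$. This gives $\mathbb EZ_n^q\ge\|S\|_{q-1}^{q-1}$, where
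$$S(\omega)=\mathbf E\exp\Big\{K+\sum_{k<n}\big(\zeta_k\omega_k-\zeta_k^2/2\big)\Big\}.$$
Use (4.6) with $\varrho^2=q-2$, and let tildes refer to a second pair of paths. For some $\eta>0$ and every $j$,
$$\|S\|_{q-1}^2\ge\|P_\varrho S\|_2^2=\mathbf E\,e^{K+\tilde K+\varrho^2\sum_k\zeta_k\tilde\zeta_k}\ge\eta^j\sum_{0\le k_1<\dots<k_j<n}\Big(\mathbf E\,e^K\prod_{i}K_{k_i}\Big)^2 .$$

Put $k_0=-3$ and $n_i=k_i-k_{i-1}-5$. If all $n_i\ge0$, we claim that
$$\mathbf E\,e^{K_{0,k_j}}\prod_{i\le j}K_{k_i}\ge\prod_{i\le j}(c\,a_{n_i}). \tag{4.7}$$
To see this, cut both paths on the windows $[k_i-1,k_i+3]$, and drop the non-negative terms $K_k$ with $|k-k_i|\le2$ from the exponent. Require both paths to enter each window in the same cube $\square_x$. With probability bounded below, they then stay near its center during $[k_i,k_i+2]$, so that $K_{k_i}\ge c$. They leave the window with joint density at least $c$ on $\square_x^2$. The stretch before the $i$-th window contributes $\sum_y\mathbb EZ_{0,n_i}(0,y)^2=a_{n_i}$. This proves (4.7).

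Take $j=\lfloor n/(m+5)\rfloor$ and sum over $0\le n_i\le m$. Then
$$\|S\|_{q-1}^2\ge\Big(\eta c^2\sum_{k\le m}a_k^2\Big)^j .$$
For large $m$ this grows exponentially in $n$. So $\Lambda(q)>0$ for every $q>2$. ∎

If $p>2$, it follows that (S) holds at $q=2$, and hence for $q$ near $2$. This completes the proof of Proposition 3.1.

### 4.4 Proof of Theorem 1.2

*Part 1.* If $p>2$, use Proposition 3.1 and Lemma 2.2. Conversely, (4.7) with $j=1$ gives
$$\mathbb EZ_n^2=\mathbf Ee^{K_{0,n}}\ge\sum_{k<n}\mathbf E\,e^{K_{0,k}}K_k\gtrsim\sum_{k<n-2}a_k .$$
So boundedness in $L^2$ implies (S) at $q=2$, hence at some $q>2$, and therefore $p>2$. Property (S) holds at $\lambda=0$, $q=2$, and so for small $\lambda$.

*Part 2.* The first claim follows from Proposition 3.1 and Lemma 2.2.

For the second, suppose that $p<\infty$ and $\mathbb P(\lim Z_n>0)>0$. Then, with positive probability, all $Z_k$ lie in a fixed compact subset of $(0,\infty)$. By (2.2), the expected mass of $Z_{0,k}(0,\cdot)$ outside the ball of radius $n^{1/2+\delta}$ is $o(1)$, uniformly in $k\le n$. By Hölder's inequality, the sum in Lemma 4.3 is then at least $cn^{1-(1/2+\delta)d(p-1)}$. This forces $p\ge1+2/d$.

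Thus $Z_n\to0$ almost surely when $p<1+2/d$. Erasing and cutting as in Lemma 2.2, and using concavity, we get $\mathbb E\mathcal M_T^{1/2}\lesssim\mathbb EZ_{\lfloor T\rfloor-2}^{1/2}\to0$.

*Part 3.* In the white case, drop the Itô correction from the Feynman–Kac formula; this does not change $\Lambda$. Then $\gamma(q)$ is convex in $\lambda$, hence continuous. So $\{\lambda:p<q\}$ is open. For $q\in[1+2/d,2]$, the set $\{\lambda:p>q\}$ is open as well, because at each of its points (S) holds for some exponent above $q$. It contains $\lambda=0$.

Let $\sigma=\|\phi\|_1\|\psi\|_2$. Then $\gamma(1)\le\lambda^2\sigma^2/2$. Confining the path to a ball of radius $\delta$ and applying Jensen's inequality gives
$$\gamma(q)\ge q^2\lambda^2\sigma_\delta^2/2-C_\delta q,\qquad\text{where }\sigma_\delta\to\sigma\text{ as }\delta\to0 .$$
Hence $p(\lambda)\to1$ as $\lambda\to\infty$. The two open sets are thus non-empty and disjoint, so they cannot cover $[0,\infty)$.

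*Part 4.* In the white case, $Z_n$ at coupling $\varrho\lambda$ is $P_\varrho$ applied to $Z_n$ at coupling $\lambda$. By (4.6), $\lambda^2(p(\lambda)-1)$ is non-increasing. Part 3 provides $\lambda_2$ and $\lambda_c$ with $p(\lambda_2)=2$ and $p(\lambda_c)=1+2/d$. The claim follows from this monotonicity and part 2. ∎

## 5 Proof of Proposition 3.2

Throughout this section, $1+2/d<p\le2$, and $q<p$ is as in Proposition 3.1.

### 5.1 From logarithmic asymptotics to regular variation

Let $\mathsf N$ be the standard normal distribution function, and $\mathsf g$ the standard Gaussian measure on $\mathbb R^j$. Ehrhard's inequality [E] states that, for closed convex sets $A,A'$ of positive measure and $0\le s\le1$,
$$\mathsf N^{-1}\big(\mathsf g(sA+(1-s)A')\big)\ge s\,\mathsf N^{-1}(\mathsf g(A))+(1-s)\,\mathsf N^{-1}(\mathsf g(A')).$$

**Lemma 5.1.** *Suppose each $Y_J$ has the form $\mu(\mathcal E_A)$ for a finite positive measure $\mu$, or is an almost sure limit of such variables. Suppose that, as $J\to\infty$,*
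$$-J^{-1}\log\mathbb P(Y_J>e^{sJ})\to ps-b>0$$
*for all $s$ in an open interval. Then, on compact subintervals, $H_J(x)=-\log\mathbb P(Y_J>e^x)$ is eventually locally Lipschitz at $x=sJ$, and $H_J'(sJ)\to p$ uniformly.*

*Proof.* Condition $\mu(\mathcal E_A)$ on the first $j$ coordinates of the noise in an orthonormal basis. By Hölder's inequality, the logarithm of the result is convex in these coordinates. Apply Ehrhard's inequality to its sublevel sets and pass to the limit. This shows that
$$G_J(x)=\mathsf N^{-1}\big(\mathbb P(Y_J\le e^x)\big)$$
is concave on every open interval where it is finite.

We have $H_J=\Theta\circ G_J$ with $\Theta=-\log(1-\mathsf N)$. As $y\to\infty$, $\Theta(y)\sim y^2/2$ and $\Theta'(y)\sim y$. So the hypothesis gives
$$J^{-1/2}G_J(sJ)\to\sqrt{2(ps-b)}.$$
When concave functions converge to a differentiable limit, their one-sided derivatives converge locally uniformly. Hence $J^{1/2}G_J'(sJ)\to p/\sqrt{2(ps-b)}$, and $H_J'=\Theta'(G_J)G_J'\to p$. ∎

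### 5.2 The tail of the partition function

By (3.1), $Z_n\to Z_\infty$ and $Z_n^*\to Z_\infty^*$ almost surely and in $L^q$.

**Proposition 5.2.** *As $v\to\infty$, $\mathbb P(Z_\infty>v)\asymp\mathbb P(Z^*_\infty>v)\asymp v^{-p}$.*

*Proof.* We treat $\mathcal T(v)=\mathbb P(Z_\infty>v)$. By Lemma 2.2, the same arguments with time reversed apply to $Z^*_\infty$.

Let $(\mathcal F_s)$ be the filtration of the noise. Let $\tau$ be the first time at which the continuous martingale $Z_s=\mathfrak m(\mathcal E_{0,s};B_0\in\square_0)$ reaches $v\ge2$. On $\{\tau<\infty\}$, put $k=\lceil\tau\rceil$ and
$$\mu(x)=v^{-1}\mathfrak m(\mathcal E_{0,\tau};B_0\in\square_0,B_{k+1}\in\square_x),\qquad\mu_*=\max_x\mu(x).$$
Then $\mu$ is a probability on $\mathbb Z^d$. Let $Z'$ be $Z_\infty$ with the noise in $[\tau,k+2]$ erased. By (2.3), $Z'/v$ is at most a constant times a convex combination of copies of $Z_\infty$ that are independent of $\mathcal F_\tau$. Together with (2.4), this gives, for admissible $\varphi$,
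$$\mathbb E[\varphi(Z_\infty/v)\mid\mathcal F_\tau]\lesssim\mathbb E\varphi(Z_\infty). \tag{5.1}$$

*Step 1: regular variation.* The Paley–Zygmund inequality and (5.1) with $\varphi(x)=x^q$ give
$$\mathcal T(v)\le\mathbb P(\tau<\infty)\lesssim\mathcal T(v/2).$$
Lemma 4.2 and (3.1) now show that $\log\mathcal T(v)\sim-p\log v$. By Lemma 5.1, $\mathcal T$ is regularly varying with index $-p$. In particular, $\mathbb P(\tau<\infty)\asymp\mathcal T(v)$.

*Step 2: the lower bound.* Since $1<p<3$, Karamata's theorem gives $\mathbb E\varphi_3(Z_\infty/v')\lesssim\mathcal T(v')$ for $v'\ge2$. Use (5.1) with $\varphi=\varphi_3(\cdot/v')$ to get $\mathcal T(vv')\le C\mathcal T(v)\mathcal T(v')$. Hence $\mathcal T(v^j)\le(C\mathcal T(v))^j$. Letting $j\to\infty$ gives $C\mathcal T(v)\ge v^{-p}$.

*Step 3: the upper bound.* We first show that $\mu_*$ is not small, with conditional probability bounded below. Condition on $\mathcal F_\tau$, truncate $Z'$ at a finite time, and reveal its cells in decreasing order of time. By (2.3), Lemma 2.1 and (3.1), the difference at the cell $(k+2+n,y)$ has norm at most $Cv(\mu*\chi*\bar w_n)(y)$. By (2.6) and Young's inequality,
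$$\mathbb E\big[|Z'/v-1|^q\mid\mathcal F_\tau\big]\lesssim\sum_n\min(\mu_*^{q-1},b_n)=:\Omega(\mu_*).$$
The function $\Omega$ is bounded and tends to $0$ at $0$.

Given the noise that was not erased, $Z_\infty/Z'$ has a bounded third moment. So, for $D>2$,
$$\mathbb P(Z_\infty>Dv\mid\mathcal F_\tau)\lesssim D^{-3}+\Omega(\mu_*).$$
On the other hand, Step 1 gives $\mathbb P(Z_\infty>Dv\mid\tau<\infty)\ge cD^{-p}$ for large $v$, with $c$ independent of $D$. Fixing $D$ large, we conclude that $\mathbb E[\Omega(\mu_*)\mid\tau<\infty]\gtrsim1$. Therefore $\mathbb E[\mu_*^p\mid\tau<\infty]\gtrsim1$.

Now erase $[\tau,k+2]$ and restart from the cube that carries the mass $\mu_*$. By (2.3) and Jensen's inequality,
$$\mathbb EZ_{M+n+2}^p\gtrsim v^p\,\mathbb E[\mu_*^p;\tau\le n]\,\mathbb EZ_M^p .$$
Apply (4.2) and let $n\to\infty$. This gives $v^p\mathbb P(\tau<\infty)\lesssim1$. ∎

### 5.3 The tail of one box

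*Proof of (b).* The derivative $\varphi_2'$ is $2$-Lipschitz and bounded by $2$. Hence $\varphi_2(x+y)\le\varphi_2(x)+\varphi_2'(x)y+4\varphi_2(y)$. Applying this to the martingale differences of $\xi$ and using (3.2), we get
$$\mathbb E\varphi_2(\xi/v)\le4\sum_{z\in Q}\mathbb E\varphi_2(\Delta_z/v)\lesssim|Q|\,\mathbb E\varphi_2(Z^*_\infty/v).$$
Proposition 5.2 gives (b), in fact for all $v\ge2$.

*Proof of (a).* We work in the larger range $\varepsilon^{-1/2}\le v\le\varepsilon^{-A}$, where $v\gg|Q|$. For $z=(l,y)\in Q$, let
$$R_z=\mathfrak m\big(\mathcal E_{Q\cap\{s<l\}};B_{l+1}\in\square_y\big).$$
This is a translate of $Z^*_\infty$ with the noise outside $Q$ erased. We count the cells with $R_z>v$ in two ways.

Suppose first that $z$ is at distance at least $L/4$ from $Q^c$. By (2.7), Lemma 2.1 and (3.1), the change caused by this erasure has $q$-th moment at most $C\sum_{|z'|\ge L/4}w(z')^q\lesssim L^{-\delta_0}$. Hence
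$$\mathbb P(R_z>v)\ge\mathbb P(Z^*_\infty>2v)-CL^{-\delta_0}v^{-q}.$$
Choose $q$ with $A(p-q)<\theta\delta_0$. Then Proposition 5.2 gives
$$\sum_{z\in Q}\mathbb P(R_z>v)\gtrsim|Q|v^{-p}. \tag{5.2}$$

Next, let $\tau$ be the first time at which the continuous martingale $Y_s=\mathbb E[Y_Q\mid\mathcal F_s]$ reaches $v$, and let $k=\lceil\tau\rceil$. Since $R_z\le Y_l$, the event $R_z>v$ implies $k\le l$.

Let $H$ equal $\mathcal E_{Q\cap\{s<\tau\}}$ where this weight differs from $1$, and $0$ elsewhere. The weight is at most $1+H$. The function $H$ depends on the path up to time $k+1$, and $\mathfrak m(H)\le v$. Put $\mu(x)=v^{-1}\mathfrak m(H;B_{k+1}\in\square_x)$.

Condition on $\mathcal F_\tau$ and treat the terms $1$ and $H$ separately. For the first, use Jensen's inequality, (3.1) and (3.2). For the second, erase $[\tau,k+2]$ and apply (2.3) and Lemma 2.1. For $l\ge k$, the conditional norms then satisfy
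$$\|R_z\|_q\lesssim1+v\,(\mu*\chi*w_{(l-k-2)^+})(y),\qquad\|Y_Q\|_q\lesssim|Q|+v\lesssim v .$$
Since $\mu$ has mass at most one, the first bound, Young's inequality and (3.1) give
$$\sum_{z\in Q}\mathbb P(R_z>v)\le v^{-q}\sum_{z=(l,y)\in Q}\mathbb E[R_z^q;k\le l]\lesssim\mathbb P(\tau<\infty).$$
The second bound and the Paley–Zygmund inequality give $\mathbb P(Y_Q>v/2)\gtrsim\mathbb P(\tau<\infty)$. Combine these with (5.2). Since $0\le Y_Q-\xi_Q\lesssim|Q|$, this proves (a).

*Proof of (c).* Let $J=\log(1/\varepsilon)$. By (a) and (b), for every $s>1/2$,
$$-J^{-1}\log\mathbb P(Y_Q>e^{sJ})\to ps-(d+1)\theta>0 .$$
Lemma 5.1 gives (c) for $Y_Q$. Passing to $\xi_Q$ multiplies the derivative by $v/(v+\mathfrak m(\Gamma_Q))$, which tends to $1$. ∎

## Appendix A. A technical lemma

**Lemma A.1.** *Let $T\ge1$, and let $\mathcal H$ be generated by the increments $X_k$ with $k\notin[2,T-3]$. For $|f|\le1$ and $y,y'\in\mathbb R^d$,*
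$$\widehat{\mathbf P}(y+B_T-B_0\in\square_0\mid\mathcal H)\lesssim T^{-d/2},$$
$$\big|\widehat{\mathbf E}[f(y+B_T-B_0)-f(y'+B_T-B_0)\mid\mathcal H]\big|\lesssim(1+|y-y'|)\,T^{-1/2}.$$

*Proof.* We may assume that $T$ is large. Condition on all increments except the $j\asymp T$ even ones with index in $[2,T-3]$. These are then independent, and each has a density of at least $c$ with respect to Wiener measure. So each can be sampled, with probability $c$, as a fresh Brownian increment.

Given the number $n$ of fresh increments and all other randomness, $B_T-B_0$ is Gaussian with covariance $nI$. The number $n$ is binomial with parameters $(j,c)$. On $\{n\ge cj/2\}$, both bounds follow from the Gaussian density. The complement has probability at most $e^{-c'T}$. ∎
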